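\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm}
\usepackage[linesnumbered,vlined,ruled]{algorithm2e}
\DontPrintSemicolon
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{invariant}[theorem]{Invariant}

\newcommand{\eps}{\varepsilon}
\newcommand{\Rot}{\mathrm{Rot}}
\newcommand{\Step}{\textsc{Step}}
\newcommand{\Mult}{\textsc{Mult}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Approximating Matching and Vertex Cover\\ in Logarithmic Space via Sparsification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that, for every fixed $\eps>0$, finds a $(1-\eps)$-approximate maximum matching of an arbitrary $n$-vertex graph using $O(\log n)$ bits of working memory. In the same space we find a $(2+\eps)$-approximate minimum vertex cover and, for every fixed $r$, an $(r+\eps)$-approximate vertex cover of a hypergraph of rank $r$. To our knowledge, no constant ratio was previously known for these problems in logarithmic space. Constant ratios were obtained in $O(\log^2 n)$ space by simulating the parallel algorithm of [Luby, SICOMP'86], and in logarithmic space for restricted graph classes.

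Our starting point is the \emph{repeated sparsification} that [Grunau et al., SODA'20] developed to save queries in local algorithms for set cover: examine many neighbors in old states of a parallel algorithm, and few in recent ones. We use this idea to save space. Random samples are replaced by expanders that evolve with the solution and are traversed in place, as in [Reingold, JACM'08]. An edge that such a sample misleads is compensated later, when a more accurate test has become affordable.
\end{abstract}

\section{Introduction}
Maximum matching and minimum vertex cover are two of the most basic problems in combinatorial optimization. Given a graph, the first asks for as many pairwise disjoint edges as possible, and the second for as few vertices as possible that together meet every edge. Both extend to hypergraphs of rank $r$, whose edges have at most $r$ vertices. Vertex cover is then also called $r$-hitting set, and it is the same as set cover with every element in at most $r$ sets.

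One scan over the edges finds a maximal matching, which solves both problems within a factor of $r$. Under the Unique Games Conjecture, no polynomial-time algorithm achieves a smaller constant for vertex cover~\cite{KR08}. The scan, however, remembers one bit per vertex. We ask what can be done when the input is read-only and the memory holds only a constant number of pointers into it. Exact solutions are unlikely in this setting, since bipartite matching is already NL-hard~\cite{CSV84}. Approximation in logarithmic space was studied systematically by Tantau~\cite{Tan07}.

\paragraph{Simulating Parallel Algorithms}
Luby's algorithm~\cite{Lub86} places maximal matching in $\mathrm{NC}^2$, and short augmenting paths turn this into a parallel approximation scheme~\cite{FGHP93}. Evaluating the circuits recursively~\cite{Bor77} takes $O(\log^2 n)$ space and $n^{O(\log n)}$ time: there are $\Theta(\log n)$ rounds, and each keeps a vertex name on the stack. Using a constant number of local rounds instead gives only polynomial ratios~\cite{KMW16}.

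\paragraph{Algorithms in Logarithmic Space}
Datta, Kulkarni and Mukherjee~\cite{DKM16} gave logspace approximation schemes for matching in bounded-degree graphs, planar graphs and related sparse classes. For vertex cover, Biswas, Raman and Saurabh~\cite{BRS21} obtained ratio $2$ in $O(\Delta\log n)$ space on graphs of maximum degree $\Delta$. On general inputs of fixed rank they obtained ratio $O(n^{\delta}/\delta)$ in $O(\delta^{-1}\log n)$ space.

\paragraph{Local Computation Algorithms}
A related line of work reduces the number of queries needed to simulate a parallel algorithm at one vertex~\cite{GU19,GMRV20,KMNT20,Gha22,CR26}. For approximate matching this number can be polynomial in $\Delta$. These simulations keep vertex names on their recursion stack and consult the same random choices repeatedly, so they do not run in deterministic logarithmic space. To our knowledge, the following question has remained open.

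\begin{quote}
\emph{Can maximum matching or minimum vertex cover be approximated within a constant factor in logarithmic space on all graphs?}
\end{quote}
We show that both can, with ratios arbitrarily close to the best known in polynomial time.

\begin{theorem}\label{thm:graph}
For every fixed $\eps>0$, a deterministic algorithm using $O(\log n)$ space finds, in any $n$-vertex graph, a matching of at least $1-\eps$ times the maximum size. If the graph is bipartite, it also finds a vertex cover of at most $1+\eps$ times the minimum size.
\end{theorem}

\begin{theorem}\label{thm:hyper}
For all fixed $r\ge 2$ and $\eps>0$, a deterministic algorithm using $O(\log n)$ space finds, in any hypergraph of rank $r$ with at most $n$ vertices and at most $n$ edges, a matching $M$ and a vertex cover $C$ with $|C|\le(r+\eps)|M|$.
\end{theorem}
No matching is larger than a vertex cover, so both outputs of Theorem~\ref{thm:hyper} are $(r+\eps)$-approximate. The two theorems are proved in Section~\ref{sec:integral}. Their hidden constants are very large and have not been optimized. Our matchings need not be maximal, and we leave open whether a maximal matching or a maximal independent set can be found in logarithmic space.

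\subsection{The Space-Bounded Model}
\begin{definition}[Logspace algorithm]
A logspace algorithm is a deterministic Turing machine with a read-only input tape and a write-only output tape that always halts and uses $O(\log N)$ work cells on inputs of length $N$.
\end{definition}
Such an algorithm runs in polynomial time. The composition of a constant number of logspace algorithms is again one, because intermediate outputs can be recomputed bit by bit. The input is a list of nonempty edges, and repeated edges are allowed.

\subsection{Roadmap and Technical Contributions}
\paragraph{The base algorithm (Section~\ref{sec:base}).}
We start from a parallel process with $O(\log n)$ rounds. An edge raises its weight by a constant factor when all its vertices are lightly loaded, and lowers it otherwise. Updates of this kind are standard~\cite{AK09,Gha16}. The difficulty is to evaluate the process with $O(1)$ bits per round.

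\paragraph{Sparsifying the neighborhoods (Section~\ref{sec:clouds}).}
We represent the weight of an edge by a number of equal \emph{particles} and join the particles at each vertex by a constant-degree expander. A particle estimates the load of its vertex by looking at nearby particles. When the weights change, the particles split and the expander is rebuilt by a replacement product and a power~\cite{RVW02}. As in Reingold's algorithm~\cite{Rei08}, this adds $O(1)$ bits to the name of a particle, and a step along an edge can be taken in place and undone. The error bound for the estimates holds for every distribution of the weight. It therefore does not matter that the weights depend on earlier estimates.

\paragraph{Repeated sparsification (Section~\ref{sec:repeated}).}
The expander bounds only the total weight of the particles with bad estimates. An edge of an optimal matching may be so light that all its particles are misled in every round, and then it never grows. Using accurate estimates throughout would bring back the $\log^2 n$ bound.

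Here we use the idea of Grunau, Mitrovi\'c, Rubinfeld and Vakilian~\cite{GMRV20}, who build on Ghaffari and Uitto~\cite{GU19}. They observe that a question about a late round costs much more than one about an early round. They therefore inspect large neighborhoods early and ever smaller ones later, and they let a failed estimate damage the solution but never the resource bound. In our algorithm a particle inspects $2^{O(a)}$ particles of the state that is $a$ rounds old. This holds $O(a)$ bits on the stack while skipping $a$ levels of the recursion, so the total is $O(\log n)$. The schedule in~\cite{GMRV20} repeatedly halves the range of rounds. Ours uses every delay $a$, and in this respect resembles the randomized simulations in~\cite{KMNT20,Gha22}.

Accurate information now arrives late. When a particle learns that an old estimate was unreliable at precision level $j$, it raises its weight for $j$ rounds, whatever the current loads are. We show that these \emph{boosts} add little weight in total, and yet compensate every single edge. Repairing decisions made on sparse samples is also the theme of the retroactive updates of Mitrovi\'c, Ramachandran, Rubinfeld and Singhal~\cite{MRRS26}.

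\paragraph{Integral solutions (Section~\ref{sec:integral}).}
The remaining steps use known techniques. We round with pairwise independence~\cite{Lub86} and improve the ratio by a constant number of repetitions. For graphs we treat short augmenting paths as the edges of a hypergraph, as in~\cite{FGK17}.

\section{Preliminaries}
\paragraph{Notation.}
Let $[d]=\{0,\dots,d-1\}$. The input is a hypergraph $H=(V,E)$ of fixed rank $r$ with $|V|,|E|\le n$, where $n\ge2$. We identify the edges with distinct numbers in $[n]$. Under weights $w\colon E\to\mathbb{R}_{\ge0}$, the \emph{load} of a vertex $v$ is $\sum_{e\ni v}w(e)$. A \emph{fractional matching} is a weight function $y$ with all loads at most $1$, and its size is $|y|=\sum_e y(e)$.

We fix $B=2^{36}$ and $K=3B$. Let $D$ be the least perfect square with $D\ge 2n$, and let $T=O(\log n)$ be the least positive integer with
\begin{equation}\label{eq:T}
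2^T>4KnD(T+1).
\end{equation}
Our algorithms produce weights $w_0,\dots,w_T$ with loads $L_0,\dots,L_T$ and totals $\Phi_k=\sum_e w_k(e)$. Averages over $k=0,\dots,T$ are written $\bar w$, $\bar L$ and $\bar\Phi$. Note that $\sum_v L_k(v)\le r\Phi_k$.

\paragraph{Relevant Facts on Expanders.}
A \emph{port graph} of degree $d$ on a finite set $X$ is an involution $\Rot$ of $X\times[d]$. If $\Rot(x,a)=(x',b)$, then port $a$ leads from $x$ to $x'$, port $b$ leads back, and we write $x^a=x'$. We identify a port graph with its symmetric stochastic matrix $W$, given by $(Wf)(x)=\frac1d\sum_a f(x^a)$. It satisfies
\begin{equation}\label{eq:dirichlet}
\sum_{x,a}\bigl(f(x)-f(x^a)\bigr)^2=2d\,\ip{f}{(I-W)f}.
\end{equation}
Let $\lambda(W)$ be the operator norm of $W$ on the vectors orthogonal to the constants. The power $W^p$ is a port graph of degree $d^p$: follow $p$ ports and return the $p$ return ports in reverse order. Duplicating all ports equally often does not change the matrix.

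\begin{theorem}[Gabber and Galil~\cite{GG81}; see {\cite[Section 8]{HLW06}}]\label{thm:GG}
For every $q\ge1$, the $8$-regular graph on $\mathbb{Z}_q^2$ that joins $(a,b)$ to $(a\pm2b,b)$, $(a\pm(2b+1),b)$, $(a,b\pm2a)$ and $(a,b\pm(2a+1))$ has $\lambda\le5\sqrt2/8$.
\end{theorem}
Taking the sixth power gives, for every perfect square $N$, a port graph $\Gamma_N$ on $[N]$ of degree $d_0=4^9$ with $\lambda(\Gamma_N)\le1/2$. Its involution is computable in $O(\log N)$ space.

\section{The Base Algorithm}\label{sec:base}
Algorithm~\ref{alg:base} is the process that we would like to simulate. Later sections do not rely on its analysis, but they follow the same two steps.

\begin{algorithm}[ht]
$w_0(e)\gets1/D$ for every edge $e$\;
\For{round $k=0$ to $T-1$}{
  \For{each edge $e$ in parallel}{
    \leIf{$L_k(v)<1$ for all $v\in e$}{$w_{k+1}(e)\gets B\,w_k(e)$}{$w_{k+1}(e)\gets w_k(e)/4$}
  }
}
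\Return $y=\bar w/B$ and $C=\{v:\bar L(v)\ge1/(4r)\}$\;
\caption{The base algorithm, with exact loads.}\label{alg:base}
\end{algorithm}

\begin{lemma}
Algorithm~\ref{alg:base} returns a fractional matching $y$ and a vertex cover $C$ with $|C|\le4Br^2|y|$.
\end{lemma}
\begin{proof}
First, loads stay bounded. A load below $1$ grows by a factor of at most $B$, and any other load decreases. Hence all loads are at most $B$, and $y$ is a fractional matching.

Second, every edge $e$ contains a vertex of load at least $1$ in more than $T/2$ rounds. Otherwise $w_T(e)\ge(B/4)^{T/2}/D>B$ by~\eqref{eq:T}. Hence $\sum_{v\in e}\bar L(v)\ge1/4$, so $C$ meets $e$. Finally, $|C|\le4r\sum_v\bar L(v)\le4r^2\bar\Phi$.
\end{proof}

\section{Sparsifying the Neighborhoods}\label{sec:clouds}
This section builds the structure from which loads are estimated. It uses the following constants, none of which depends on $n$:
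\[
p=264B,\qquad d=(4d_0)^p,\qquad m=4d,\qquad h=\text{the least integer with }4^{h-1}\ge r^2(2Bm)^8.
\]
The numbers $m/4$, $m$ and $Bm$ are powers of $4$, and hence perfect squares.

\subsection{Particles and Clouds}
A \emph{slot} is a pair $(v,s)\in V\times[D]$. It is \emph{real} if $s$ is an edge containing $v$, and \emph{dummy} otherwise. Let $X_0$ be the set of slots. Given multiplicities $\mu_k\colon X_k\to\{m/4,\,m,\,Bm\}$, let
\[
X_{k+1}=\{(x,i):x\in X_k,\ i\in[\mu_k(x)]\}.
\]
The elements of $X_k$ are the \emph{particles} of round $k$. They are strings $(v,s,i_0,\dots,i_{k-1})$. The prefix $(v,s,i_0,\dots,i_{\ell-1})$ is the \emph{ancestor} in round $\ell$, and a particle is real or dummy according to its slot. The particles that begin with $v$ form the \emph{cloud} $X_k(v)$. Every particle of round $k$ has weight $\omega_k=1/(Dm^k)$.

The multiplicities are chosen in Section~\ref{sec:repeated} and obey two rules. Dummy particles get multiplicity $m$. Real particles that differ only in their first entry get equal multiplicities.

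By the second rule and induction, the same digit strings $(i_0,\dots,i_{k-1})$ occur in the slots $(v,e)$ for all $v\in e$. The $|e|$ particles that share $e$ and one such string form a \emph{bundle} of $e$. The ancestors of its members again form a bundle. We give each bundle weight $\omega_k$ and let $w_k(e)$ be the total weight of the bundles of $e$. Thus $w_0(e)=1/D$, and $L_k(v)$ is the weight of the real particles in $X_k(v)$. In one round the weight of a bundle is multiplied by $\mu_k/m\in[1/4,B]$ and shared among its children.

By the first rule, the dummy particles of $X_k(v)$ have a total weight $c(v)$ that does not depend on $k$. Since $D\ge2n$, we have $c(v)\in[1/2,1]$. The fraction of real particles in the cloud is therefore
\begin{equation}\label{eq:rho}
\rho_k(v)=\frac{L_k(v)}{L_k(v)+c(v)}.
\end{equation}

\subsection{Maintaining Expansion}
We define a port graph $W_k$ of degree $d$ on each cloud, with involution $\Rot_k$. The graph $W_0$ is $\Gamma_D$ with its ports duplicated. Given $W_k$ and $\mu_k$, define three graphs on $X_{k+1}(v)$.
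\begin{itemize}
\item $F$ places a copy of $\Gamma_{\mu_k(x)}$ on each \emph{fiber} $\{x\}\times[\mu_k(x)]$.
\item $S$ is the involution that maps $(x,i)$ to $\Rot_k(x,i)$ if $i<d$, and fixes $(x,i)$ otherwise. It is well defined because every multiplicity is at least $d$.
\item $Z=\frac12I+\frac14F+\frac14S$ is a port graph of degree $4d_0$. It has $2d_0$ loops, the $d_0$ ports of $F$, and $d_0$ ports that apply $S$.
\end{itemize}
We set $W_{k+1}=Z^p$, which again has degree $d$.

\begin{lemma}\label{lem:expand}
For any choice of multiplicities, $\lambda(W_k)\le1/2$ on every cloud and for every $k$.
\end{lemma}
\begin{proof}
The claim holds for $k=0$. Assume it for $k$, and let $f$ be a function on $X_{k+1}(v)$ with mean zero. Write $f=f_1+f_2$, where $f_1$ is constant on each fiber and $f_2$ has mean zero on each fiber. Let $u(x)$ be the value of $f_1$ on the fiber of $x$, and let $\gamma$ be the mean of $u$ over $X_k(v)$. By~\eqref{eq:dirichlet} and the induction hypothesis,
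\[
\|f_1-Sf_1\|^2=\sum_{x}\sum_{a\in[d]}\bigl(u(x)-u(x^a)\bigr)^2\ge d\sum_x(u(x)-\gamma)^2.
\]
The function $f_1$ has mean zero, and fibers have size at most $Bm=4Bd$. Hence
\[
\|f_1\|^2\le\|f_1-\gamma\|^2\le4B\|f_1-Sf_1\|^2\le8B\|f-Sf\|^2+32B\|f_2\|^2,
\]
where the last step uses $\|f_1-Sf_1\|\le\|f-Sf\|+2\|f_2\|$. Moreover, $\|f-Sf\|^2=2\ip{f}{(I-S)f}$ and $\|f_2\|^2\le2\ip{f}{(I-F)f}$. Therefore
\[
\|f\|^2=\|f_1\|^2+\|f_2\|^2\le16B\ip{f}{(I-S)f}+(64B+2)\ip{f}{(I-F)f}\le264B\,\ip{f}{(I-Z)f}.
\]
Since $Z$ is positive semidefinite, $\lambda(Z)\le1-1/p$. Thus $\lambda(Z^p)\le1/2$.
\end{proof}

\subsection{Estimating Loads}
Let $f_k$ be the indicator function of the real particles of round $k$. For $j\ge0$, the \emph{estimate of level $j$} is
\[
g_{k,j}=W_k^{h(j+1)}f_k.
\]
In words, $g_{k,j}(x)$ is the fraction of walks of length $h(j+1)$ from $x$ that end at a real particle.

\begin{lemma}\label{lem:estimate}
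For all $k$, $j$ and $v$,
\[
\omega_k\sum_{x\in X_k(v)}\bigl(g_{k,j}(x)-\rho_k(v)\bigr)^2\le4^{-h(j+1)}L_k(v).
\]
\end{lemma}
\begin{proof}
On $X_k(v)$ the function $f_k$ has mean $\rho_k(v)$, so $\|f_k-\rho_k(v)\|^2\le\|f_k\|^2=L_k(v)/\omega_k$. Now apply Lemma~\ref{lem:expand}.
\end{proof}

\section{Repeated Sparsification}\label{sec:repeated}
We now choose the multiplicities. A bundle normally acts on its level-$0$ estimates for the current round. It also reviews each earlier round, at a level proportional to the age of that round. The review compares consecutive levels, since the true load is not available.

\begin{definition}
For $j\ge1$, a particle $x\in X_k$ is \emph{$j$-unstable} if $|g_{k,j}(x)-g_{k,j-1}(x)|>2^{-j-2}$. A bundle is $j$-unstable if one of its members is.
\end{definition}

\begin{algorithm}[ht]
\For{round $k=0$ to $T-1$}{
  \For{each bundle $b$ of round $k$ in parallel}{
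    $b$ is \emph{clear} if $g_{k,0}(x)<1/2$ for all $x\in b$\;
    $b$ is \emph{boosted} if, for some $j\ge1$ and $a\le k$ with $j\le a<2j$, its ancestor in round $k-a$ is $j$-unstable\;
    for all $x\in b$, set $\mu_k(x)\gets Bm$ if $b$ is clear or boosted, and $\mu_k(x)\gets m/4$ otherwise\;
  }
  set $\mu_k(x)\gets m$ for all dummy particles $x$, and form $X_{k+1}$ and $W_{k+1}$\;
}
$y(e)\gets\bar w(e)/(2K)$ if $\bar L(v)\le2K$ for all $v\in e$, and $y(e)\gets0$ otherwise\;
\Return $y$ and $C=\{v:\bar L(v)\ge1/(24r)\}$\;
\caption{A variant of Algorithm~\ref{alg:base} that can be simulated in $O(\log n)$ space.}\label{alg:main}
\end{algorithm}

Algorithm~\ref{alg:main} obeys both rules of Section~\ref{sec:clouds}. It is well defined, as $\mu_k$ depends only on $W_0,\dots,W_k$. The rest of this section proves the following result.

\begin{theorem}\label{thm:frac}
The output of Algorithm~\ref{alg:main} can be computed in $O(\log n)$ space. It consists of a fractional matching $y$ and a vertex cover $C$ with $|C|\le\kappa|y|$, where $\kappa=96Kr^2$.
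\end{theorem}

\subsection{Simulation of Algorithm~\ref{alg:main} in Logarithmic Space}
We keep a single \emph{register} $(v,s,i_0,\dots,i_{T-1})$ of $O(\log n)$ bits, a global round counter, and a recursion stack. A shared scratch area of $O(\log n)$ bits serves for operations that make no recursive calls. These are evaluating $\Gamma_D$, testing whether a slot is real, and looking up the vertices of an edge. We define two procedures, $\Step_k$ and $\Mult_k$, that satisfy the following.

\begin{invariant}\label{inv}
Each procedure is called only when the prefix $x=(v,s,i_0,\dots,i_{k-1})$ of the register lies in $X_k$, and it accesses no later digit.
\begin{enumerate}
\item $\Step_k(a)$ replaces $x$ by $x'$ and returns $b$, where $\Rot_k(x,a)=(x',b)$.
\item $\Mult_k$ returns $\mu_k(x)$ and leaves the register as it found it.
\end{enumerate}
\end{invariant}

\paragraph{Description of $\Step_k$.}
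For $k=0$ we use the scratch area. For $k\ge1$, the port $a$ encodes $p$ ports of $Z$, which we follow one after another while recording the return ports. A loop needs no action. For a port of $F$, we call $\Mult_{k-1}$ to learn the size of the fiber and update the digit $i_{k-1}$ from a table of constant size. For a port of $S$, if $i_{k-1}<d$, we call $\Step_{k-1}(i_{k-1})$ and overwrite $i_{k-1}$ with the returned port. The procedure holds $O(1)$ bits during each of its calls.

\paragraph{Computing an estimate.}
To compute $g_{\ell,j}$ at the round-$\ell$ prefix of the register, we enumerate the $d^{h(j+1)}$ port sequences. For each one we follow it with $\Step_\ell$, storing the return ports. We increment a counter if the slot reached is real, and then follow the return ports in reverse order. This restores the register. The later digits may not describe a particle in the meantime, but they are not read. The sequence, the return ports and the counter occupy $O(j+1)$ bits.

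\paragraph{Description of $\Mult_k$.}
If the slot is dummy, we return $m$. Otherwise we can move between the members of the bundle, and of each of its ancestors, by changing only the entry $v$. To undo this it suffices to remember the position of the original vertex in the edge $s$, which takes $O(1)$ bits.

We first decide whether the bundle is clear. This calls $\Step_k$ while holding $O(1)$ bits. Then, for $a=1,\dots,k$ and $a/2<j\le a$, we compute $g_{k-a,j}$ and $g_{k-a,j-1}$ exactly at every member of the ancestor in round $k-a$. This decides whether the bundle is boosted. It calls $\Step_{k-a}$ while holding $O(a)$ bits, including the loop variables. The round counter is lowered by $a$ before such a call and raised by $a$ after it.

\begin{lemma}\label{lem:space}
The output of Algorithm~\ref{alg:main} can be computed in $O(\log n)$ space.
\end{lemma}
\begin{proof}
Give $\Step_k$ height $2k$ and $\Mult_k$ height $2k+1$. Every call goes to a smaller height, so the procedures terminate, and Invariant~\ref{inv} follows by induction on the height. A procedure of height $\eta$ that calls one of height $\eta'$ holds $O(\eta-\eta')$ bits meanwhile, including delimiters on the stack. These amounts telescope along any chain of calls, and the topmost procedure holds $O(T)$ bits. Hence the stack has $O(T)=O(\log n)$ bits.

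To compute $w_k(e)$, fix $v\in e$ and enumerate all strings in $[Bm]^k$. A string describes a particle of the slot $(v,e)$ exactly if each digit $i_\ell$ is smaller than the multiplicity of the preceding prefix. We check this with $\Mult_0,\Mult_1,\dots$, stopping at the first violation, and count the valid strings. The values $\bar w(e)$ and $\bar L(v)$ are fractions with denominator $(T+1)Dm^T$ and numerators of $O(\log n)$ bits. So $y$ and $C$ can be computed exactly.
\end{proof}

\subsection{Bounding the Weight of Bad Particles}
\begin{lemma}\label{lem:unstable}
Let $k\le T$ and $v\in V$.
\begin{enumerate}
\item[(a)] The $j$-unstable particles of $X_k(v)$ have total weight at most $64\cdot4^{-(h-1)j}L_k(v)$.
\item[(b)] No particle of $X_k(v)$ is $j$-unstable with $j>T/8$.
\item[(c)] If $x\in X_k(v)$ is not $j$-unstable for any $j$, then $|g_{k,0}(x)-\rho_k(v)|\le1/4$.
\end{enumerate}
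\end{lemma}
\begin{proof}
By Lemma~\ref{lem:estimate} and the triangle inequality, $\omega_k\|g_{k,j}-g_{k,j-1}\|^2\le4\cdot4^{-hj}L_k(v)$ on the cloud. A $j$-unstable particle contributes more than $\omega_k4^{-j}/16$ to the left side. This gives (a).

If a $j$-unstable particle exists, then (a) gives $4^{(h-1)j}\le64L_k(v)/\omega_k\le64D(Bm)^T$. The last quantity is at most $(2Bm)^T$ by~\eqref{eq:T}. Since $4^{h-1}\ge(2Bm)^8$, we get (b).

For (c), $g_{k,j}(x)$ tends to $\rho_k(v)$ as $j\to\infty$, and $\sum_{j\ge1}2^{-j-2}=1/4$.
\end{proof}

Let $\beta_k$ be the total weight of the boosted bundles of round $k$.

\begin{lemma}\label{lem:boost}
For every $k<T$, we have $\beta_k\le\Phi_k/(8Br)$.
\end{lemma}
\begin{proof}
Fix $j\ge1$ and $a\le k$ with $j\le a<2j$. Summing Lemma~\ref{lem:unstable}(a) over all vertices, the $j$-unstable bundles of round $k-a$ weigh at most $64r\,4^{-(h-1)j}\Phi_{k-a}$. Their descendants in round $k$ weigh at most $B^a$ times as much, and $\Phi_{k-a}\le4^a\Phi_k$. There are at most $j\le2^j$ values of $a$ for each $j$. Hence
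\[
\beta_k\le64r\,\Phi_k\sum_{j\ge1}\theta^j,\qquad\text{where }\theta=2(4B)^2\,4^{-(h-1)}.
\]
The choice of $h$ gives $\theta\le1/(2^{10}Br^2)$. So $\beta_k\le128r\theta\,\Phi_k\le\Phi_k/(8Br)$.
\end{proof}

\subsection{Approximation Proof}
We follow the two steps of Section~\ref{sec:base}. Loads are no longer bounded at every vertex, but their excess is small on average.

\begin{lemma}\label{lem:matching}
The function $y$ is a fractional matching with $|y|\ge\bar\Phi/(4K)$.
\end{lemma}
\begin{proof}
Write $z_+=\max(z,0)$ and $\Psi_k=\sum_v(L_k(v)-K)_+$, so that $\Psi_0=0$. Let $\beta_k(v)$ be the weight of the boosted bundles of edges containing $v$.

If $L_k(v)<3$, then $L_{k+1}(v)\le K$. Suppose that $L_k(v)\ge3$. Then $\rho_k(v)\ge3/4$ by~\eqref{eq:rho}. A clear bundle of an edge containing $v$ has a member $x\in X_k(v)$ with $g_{k,0}(x)<1/2$. By Lemma~\ref{lem:estimate}, such particles weigh at most $16\cdot4^{-h}L_k(v)\le L_k(v)/(4B)$. Clear and boosted bundles multiply their weight by $B$, and all others divide it by $4$. Hence $L_{k+1}(v)\le L_k(v)/2+B\beta_k(v)$. In both cases,
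\[
(L_{k+1}(v)-K)_+\le\tfrac12(L_k(v)-K)_++B\beta_k(v).
\]
Summing over $v$ and using Lemma~\ref{lem:boost} gives $\Psi_{k+1}\le\Psi_k/2+\Phi_k/8$. Summing over $k$ then gives $\sum_{k=0}^T\Psi_k\le\frac14\sum_{k=0}^T\Phi_k$. By convexity,
\[
\sum_v(\bar L(v)-K)_+\le\bar\Phi/4.
\]
A vertex with $\bar L(v)>2K$ has $\bar L(v)\le2(\bar L(v)-K)$. So the edges containing such a vertex have total $\bar w$-weight at most $\bar\Phi/2$. The remaining edges put load at most $2K$ on every vertex, and dividing by $2K$ proves the lemma.
\end{proof}

The next lemma is where the boosts are needed. It holds for every edge, however light.

\begin{lemma}\label{lem:cover}
The set $C$ is a vertex cover.
\end{lemma}
\begin{proof}
Fix an edge $e$. Call a round $k<T$ \emph{heavy} if $\rho_k(v)\ge1/4$ for some $v\in e$. For this vertex, \eqref{eq:rho} gives $L_k(v)\ge1/6$. If more than $T/2$ rounds are heavy, then $\sum_{v\in e}\bar L(v)\ge T/(12(T+1))\ge1/24$, so $C$ meets $e$. We assume that at most $T/2$ rounds are heavy and derive a contradiction.

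Let $b_T$ be any bundle of $e$ in round $T$, and let $b_0,\dots,b_{T-1}$ be its ancestors. Let $U$ be the number of rounds $k<T$ in which $b_k$ is clear or boosted. Call a round $k<T$ \emph{bad} if $b_k$ is $j$-unstable for some $j$. If round $k$ is neither heavy nor bad, then $b_k$ is clear by Lemma~\ref{lem:unstable}(c).

We claim that there are at most $2U+T/4$ bad rounds. Take the first bad round $\ell$, choose $j$ such that $b_\ell$ is $j$-unstable, and select the interval $[\ell,\ell+2j)$. Repeat with the first bad round after this interval, until there is none. The selected intervals are disjoint and contain all bad rounds. Each of them except possibly the last lies within $[0,T)$. For such an interval, $b_k$ is boosted in each of the $j$ rounds $k\in[\ell+j,\ell+2j)$. These intervals therefore have total length at most $2U$. The last interval has length at most $T/4$ by Lemma~\ref{lem:unstable}(b). This proves the claim.

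It follows that $T\le T/2+(2U+T/4)+U$, that is, $U\ge T/12$. Hence
\[
\prod_{k<T}\mu_k(b_k)\ge m^T\,B^{T/12}\,4^{-T}=(2m)^T,
\]
where $\mu_k(b_k)$ denotes the common multiplicity of the members of $b_k$. The bundles of $e$ in rounds $0,\dots,T$ form a rooted tree in which $b_k$ has $\mu_k(b_k)$ children. A uniformly random descent from the root reaches each leaf with probability at most $(2m)^{-T}$. So there are at least $(2m)^T$ leaves, and $w_T(e)\ge2^T/D$.

On the other hand, $|y|\le|E|\le n$, so Lemma~\ref{lem:matching} gives $w_T(e)\le(T+1)\bar\Phi\le4Kn(T+1)$. This contradicts~\eqref{eq:T}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
Lemmas~\ref{lem:space}, \ref{lem:matching} and~\ref{lem:cover} give the space bound and the feasibility of both outputs. Moreover, $|C|\le24r\sum_v\bar L(v)\le24r^2\bar\Phi\le96Kr^2|y|$.
\end{proof}

\section{From Fractional to Integral Solutions}\label{sec:integral}
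Each algorithm in this section is a composition of a constant number of logspace algorithms.

\subsection{Hypergraphs of Fixed Rank}
\begin{lemma}\label{lem:round}
A logspace algorithm finds a matching $M$ and a vertex cover $C$ of $H$ with $|C|\le8r\kappa|M|$.
\end{lemma}
\begin{proof}
Assume that $E\ne\emptyset$, and take $y$ and $C$ from Theorem~\ref{thm:frac}. Then $|y|\ge1/\kappa$. Let $P$ be the least prime with $P\ge4r\kappa n$, and let $\pi_e=\lfloor Py(e)/(2r)\rfloor/P$. We have
\[
\sum_e\pi_e\ge\frac{|y|}{2r}-\frac nP\ge\frac{|y|}{4r}.
\]
For uniformly random $\alpha_0,\alpha_1\in[P]$, mark the edge $e$ if $(\alpha_0+\alpha_1e)\bmod P<P\pi_e$. The marks are pairwise independent, and $e$ is marked with probability $\pi_e$. Keep each marked edge that meets no other marked edge. The values $\pi_{e'}$ of the edges meeting $e$ sum to at most $1/2$, so $e$ is kept with probability at least $\pi_e/2$. Hence some pair $(\alpha_0,\alpha_1)$ yields a matching of size at least $|y|/(8r)$. We try all $P^2$ pairs and output the largest matching.
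\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Let $t=\lceil8r\kappa/\eps\rceil$ and $H_1=H$. For $i=1,\dots,t$, apply Lemma~\ref{lem:round} to $H_i$ to get $M_i$ and $C_i$. Let $H_{i+1}$ consist of the edges of $H_i$ that meet no edge of $M_i$. Then $M=M_1\cup\dots\cup M_t$ is a matching, and $|M_i|\le|M|/t$ for some $i$. The set $C_i$ covers $H_i$, and every other edge of $H$ contains a vertex of $M$. So $C_i$ together with the vertices of $M$ is a vertex cover. Its size is at most $8r\kappa|M|/t+r|M|\le(r+\eps)|M|$.
\end{proof}

\subsection{Approximation Schemes for Graphs}
The proof uses the counting of short augmenting paths by Hopcroft and Karp~\cite{HK73}. Its second part follows the approximate version of K\H{o}nig's theorem of Faour and Kuhn~\cite{FK20}.

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Let $\nu$ be the maximum size of a matching in the graph $G$, and let $q=\lceil2/\eps\rceil$ and $r=2q+2$. For a matching $M$, let $H_M$ be the hypergraph on the vertices of $G$ with one edge for each $M$-augmenting path that contains at most $q$ edges of $M$. It has rank at most $r$ and $n^{O(r)}$ edges, and it can be listed in logarithmic space.

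\emph{Matching.} Suppose that $|M|<(1-\eps)\nu$. The symmetric difference of $M$ and a maximum matching contains more than $\eps\nu$ vertex-disjoint augmenting paths. At most $|M|/q\le\eps\nu/2$ of them contain more than $q$ edges of $M$. So $H_M$ has a matching of size at least $\eps\nu/2$. Theorem~\ref{thm:hyper}, with error parameter $1$, finds one of size at least $\eps\nu/(2r+2)$. Augmenting along these paths increases $|M|$ by that amount. Starting from $M=\emptyset$, after $\lceil(2r+2)/\eps\rceil$ repetitions we have $|M|\ge(1-\eps)\nu$.

\emph{Bipartite vertex cover.} Let $\delta=\eps/(4r+4)$, and use the first part to find $M$ with $|M|\ge(1-\delta)\nu$. Every matching of $H_M$ has size at most $\delta\nu$. So Theorem~\ref{thm:hyper} finds a vertex cover of $H_M$ of size at most $(r+1)\delta\nu=\eps\nu/4$. Let $Q$ consist of its vertices and their partners in $M$, so that $|Q|\le\eps\nu/2$. Let $M'$ be the part of $M$ in $G'=G-Q$. Then $G'$ has no $M'$-augmenting path with at most $q$ matched edges.

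Find a bipartition $(A,A')$ of $G'$ in logarithmic space~\cite{Rei08}, and let $A_0$ be the unmatched vertices of $A$. For $i=1,\dots,q$, let $A'_i$ be the set of neighbors of $A_{i-1}$ outside $A'_1\cup\dots\cup A'_{i-1}$. All its vertices are matched, as otherwise there would be a short augmenting path. Let $A_i$ be the set of their partners. Choose $i$ with $|A'_i|\le|M'|/q\le\eps\nu/2$. The set
\[
(A'_1\cup\dots\cup A'_i)\ \cup\ \bigl(A\setminus(A_0\cup\dots\cup A_{i-1})\bigr)
\]
covers $G'$ and contains only matched vertices. It has two vertices of each edge of $M'$ that meets $A'_i$, and one vertex of every other edge of $M'$. Adding $Q$ gives a vertex cover of $G$ of size at most $(1+\eps)\nu$. Every vertex cover has size at least $\nu$.
\end{proof}

\end{document}
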